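# Irregular WZNW blocks and Toda blocks: the KZ–BPZ correspondence for $\mathfrak{gl}_N$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the genus-zero Knizhnik–Zamolodchikov connection for $\mathfrak{gl}_N$ is birationally equivalent to the connection on conformal blocks of the $\mathcal W_N$-algebra with additional degenerate fields. The level is any noncritical one, and the poles at finite distance have arbitrary orders. The equivalence was known for $N=2$, while for $N=3$ it was known to fail in Sklyanin's variables. The correct variables depend on the level. They come from an explicit realisation of the $\mathcal W_N$-algebra as the commutant of the mirabolic currents in a localised affine vertex algebra.

## Introduction and main results

The conformal blocks of the Wess–Zumino–Novikov–Witten model (WZNW) on the sphere solve the Knizhnik–Zamolodchikov equations (KZ). For $\mathfrak{sl}_2$ they have a second description, due to Feigin, Frenkel and Stoyanovsky [St]. In Sklyanin's separated variables [Sk], KZ becomes the Belavin–Polyakov–Zamolodchikov system (BPZ) for Virasoro blocks with a degenerate field at each separated variable. This underlies the $H_3^+$–Liouville relation [RT] and the duality of surface operators of [FGT]. Irregular singularities were included in [GL], and Sun [Su] recently proved a general irregular version, again for $\mathfrak{sl}_2$.

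Felder and Rembado [FR] defined irregular WZNW blocks for every simple Lie algebra, and derived Reshetikhin's irregular KZ connection [Re] on them. They suggested that this should carry [GL] beyond $\mathfrak{sl}_2$. The expected partner of $\mathfrak{sl}_N$ is Toda theory, whose symmetry is the algebra $\mathcal W_N$. But there is an obstacle already for simple poles: Ribault [Ri] showed that for $\mathfrak{sl}_3$, in Sklyanin's variables, KZ agrees with the $\mathcal W_3$ null-vector equations only at the critical level. The higher-rank question is raised again in [FGT]. The higher-rank relations of [CHR] involve nonprincipal $\mathcal W$-algebras instead.

Here we establish the correspondence for all $N$. Let $k\neq0$ be the level shifted by the dual Coxeter number, $A(z)$ the matrix of currents, and $v\in\mathbb C^N$ a nonzero vector. Everything follows from one noncommutative linear equation for operators $W_1,\dots,W_N$:
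$$\nabla^Nv+\sum_{j=1}^N(\nabla^{N-j}v)\,W_j=0,\qquad \nabla=(k-1)\,\partial_z+A(z).\tag{0.1}$$

We first read (0.1) in the vacuum module $\mathbb V$. Let $\mathfrak p$ be the *mirabolic* subalgebra, i.e. the annihilator of $v$.

**Theorem 1** (Prop. 4.4 and § 6). *There is a polynomial $B$ in the currents of $\mathfrak p$, with symbol $\det(v,Av,\dots,A^{N-1}v)$, such that $W_jB\in\mathbb V$. The $\mathfrak p[[s]]$-invariant elements of $\bigcup_m\mathbb VB^{-m}$ form a vertex algebra. It is isomorphic to the principal $\mathcal W$-algebra of $\mathfrak{gl}_N$, and the $W_j$ correspond to the Miura generators.*

Next we mark points $t_i$, with poles of orders $r_i$, and put $g=\binom N2(\sum_ir_i-1)$. Let $K$ be the skew field generated over $\mathbb C(t)$ by the truncated currents at these points. The commutant $K^{\mathfrak p}$ of the diagonal $\mathfrak p$ contains all invariant operators, and in particular the Hamiltonians of the irregular KZ connection $\nabla^{\rm KZ}$. Let $\mathcal D$ be the algebra of rational differential operators in $g$ variables, depending on the $t_i$ and on the Casimirs, and let $\mathbb D$ be its skew field of fractions.

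**Theorem 2** (§§ 4–5). *The operators $B(z)$ commute. Their zeros $q_1,\dots,q_g$ have conjugate momenta $p_1,\dots,p_g$, and this identifies $K^{\mathfrak p}$ with $\mathbb D^{S_g}$. There are commuting operators $\Theta_i\in\partial_{t_i}+K^{\mathfrak p}$ which commute with all the $q_\ell$ and $p_\ell$.*

Thus $\Theta_i$ is the derivative along $t_i$ at fixed separated variables. Finally, let $(\mathscr T,\nabla^{\mathcal W})$ be the space of $\mathcal W_N$-covacua with irregular modules at the $t_i$ and degenerate modules at the $q_\ell$ (Def. 1.2). Our main result is the following.

**Theorem 3** (§ 7). *There is an injective $\mathcal D$-linear map $\Phi\colon\mathscr T\to\mathbb D$, sending the product of the cyclic vectors to $1$, such that*
$$\Phi(\nabla^{\mathcal W}_{t_i}m)=\nabla^{\rm KZ}_i\circ\Phi(m)-\Phi(m)\circ\Theta_i .$$
*Hence $m\otimes\xi\mapsto\Phi(m)\xi$ is an isomorphism of flat connections*
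$$(\mathscr T,\nabla^{\mathcal W})\otimes_{\mathcal D}(\mathbb D,\Theta)\ \xrightarrow{\ \sim\ }\ (\mathbb D,\nabla^{\rm KZ}).$$

The tensor product over $\mathcal D$ is the algebraic form of integrating a Toda block against a kernel over the positions of the degenerate fields. In Cor. 8.1 we apply this to the blocks of [FR].

There is no conflict with [Ri], where the separated variables do not depend on the level. For $N=3$, let $c=(A_{21},A_{31})^T$ and let $M$ be the lower right block of $A$. Then $B=c\wedge\bigl(Mc+(k-1)\partial c\bigr)$.

The correspondence is birational: differential operators are inverted, and the $t_i$ and the Casimirs are treated as variables. We keep a tame point at infinity, we vary only the positions of the poles, and we do not study the convergence of integral transforms.

Several ideas are borrowed.

- At $k=0$, equation (0.1) is the quantum Cayley–Hamilton identity of Chervov–Talalaev [CT].
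- Apparent singularities are classical Darboux coordinates for the Schlesinger system [DM].
- Deriving commutativity from correlators goes back to [FFR], and recovering Hamiltonians from a linear system appears in [BT].
- Theorem 1 is a form of inverse Hamiltonian reduction. For $N=2$ it is the Semikhatov–Adamović realisation [Ad]; see [Fe, BN] for reduction by stages in type $A$.
- Microlocal vertex algebras are used in [AKM].

## Layout of the paper

In § 1 we define the two connections. In § 2 we introduce the algebras in which we compute. In § 3 we solve (0.1). In § 4 we construct $q$, $p$, $\Theta$ and $B$. In § 5 we derive the null-vector equations and finish the proof of Thm. 2. Theorems 1 and 3 are proved in §§ 6 and 7, and § 8 treats singular modules. Appendix A recalls microlocalisation, and Appendix B contains four computations. Remarks end with △.

## 1. Setup

Let $N\ge2$, and let $\mathfrak g=\mathfrak{gl}_N$ act on $V=\mathbb C^N$. Put $v=e_1$ and $\nu=\binom N2$. Let $P\subset GL_N$ be the stabiliser of $v$. Its Lie algebra $\mathfrak p$ is spanned by the matrix units $E_{ba}$ with $a\ge2$, and $\mathfrak p_0=[\mathfrak p,\mathfrak p]$ is the traceless part.

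The affine Lie algebra of *shifted level* $c$ is defined by the form
$$\kappa_c(x,y)=(c-N)\operatorname{tr}(xy)+\operatorname{tr}x\,\operatorname{tr}y .$$
Fix $k\neq0$ and put $\alpha=k-1$. We write scalar differential operators using a symbol $\mathsf D$ with $[\mathsf D,a]=\alpha\,\partial a$.

### 1.1. The irregular KZ connection

Take finitely many points $t_i$ and depths $r_i\ge1$, with $d=\sum_ir_i\ge2$. Set
$$f(z)=\prod_i(z-t_i)^{r_i},\qquad g=\nu(d-1),\qquad \Bbbk=\mathbb C(t),\qquad \mathcal U=\Bbbk\otimes\bigotimes_iU\bigl(\mathfrak g[s]/s^{r_i}\bigr),$$
and $K=\operatorname{Frac}\mathcal U$. If $X(s)$ is a $\mathfrak g$-valued function regular at the $t_i$, let $\operatorname{ev}(X)\in\mathcal U$ be the sum of its truncated Taylor expansions. The currents are $x(z)=\operatorname{ev}\bigl(x/(z-s)\bigr)$, and $A(z)_{ab}=E_{ba}(z)$. The connection is
$$\nabla_i^{\rm KZ}=\partial_{t_i}+\frac1kH_i,\qquad H_i=\frac12\operatorname{Res}_{z=t_i}\operatorname{tr}A(z)^2 .\tag{1.1}$$
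Up to central terms coming from the trace, this is the universal connection of [FR, § 10] for $\mathfrak{sl}_N$, with a tame point at infinity.

### 1.2. Casimirs

Fix $i$, and write $\zeta=z-t_i$, $r=r_i$ and $\hbar=r\zeta^{r-1}$. The classes $\Lambda_x$ of $\zeta^rx(z)$ modulo $\zeta^r$ satisfy
$$[\Lambda_x,\Lambda_y]=\hbar\Lambda_{[x,y]},\qquad[xs^m,\Lambda_y]=\zeta^m\Lambda_{[x,y]} .$$
By the first relation the Capelli–Cayley–Hamilton identity applies [Mo, § 7.2]. It gives a monic polynomial $\sum_jc_{ij}(\zeta)X^{N-j}$, with $\deg c_{ij}<r$, which annihilates $\zeta^rA(z)$ modulo $\zeta^r$. By the second relation its coefficients are central. On the singular module of character $\chi$ it acts by $\prod_a\bigl(X-\zeta^r\lambda_a+(a-1)\hbar\bigr)$, where $\lambda_a=\sum_m\chi(E_{aa}s^m)\zeta^{-m-1}$.

Let $Z$ be the algebra generated by the $Nd$ coefficients of the $c_{ij}$, for all $i$ and $j\geq1$. Their symbols are coefficients of characteristic polynomials, so they are algebraically independent. Define $\gamma_{ij}$ by
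$$\zeta^{-rN}\sum_jc_{ij}(\zeta)\,(\zeta^r\mathsf D)^{N-j}=\sum_j\gamma_{ij}(\zeta)\,\mathsf D^{N-j}.$$

### 1.3. Toda covacua

Take bosons with $J_a(z)J_b(w)\sim k\delta_{ab}(z-w)^{-2}$, and write
$$(\mathsf D-J_N)\cdots(\mathsf D-J_1)=\sum_{j=0}^NU_j\,\mathsf D^{N-j}.\tag{1.2}$$
The fields $U_1,\dots,U_N$ freely generate the principal $\mathcal W$-algebra $\mathcal W$ of shifted level $k$ [AM]. The translation operator $L_{-1}$ is the residue of
$$T=\tfrac1k\bigl(\tfrac12{:}U_1^2{:}-U_2\bigr),$$
since this field differs from $\frac1{2k}\sum_a{:}J_a^2{:}$ by a derivative.

**Definition 1.1.** The *irregular module* $M_i$ is the universal smooth $Z\otimes\mathcal W$-module generated by a vector $m_i$ with
$$U_j(\zeta)m_i=\gamma_{ij}(\zeta)m_i+O\bigl(\zeta^{-(j-1)r_i}\bigr),\qquad1\le j\le N.\tag{1.3}$$
The *degenerate module* is the universal smooth $\mathcal W$-module generated by a vector $u_0$ with
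$$U_j(\zeta)u_0=-\frac k\zeta u_{j-1}+u_j-L_{-1}u_{j-1}+O(\zeta),\qquad1\le j\le N,\tag{1.4}$$
for some vectors $u_1,\dots,u_{N-1}$, and $u_N=0$.

*Remark.* These are the usual modules of Toda theory. Relation (1.3) holds for the Fock vector on which $J_a(\zeta)$ has polar part $\lambda_a-(a-1)kr_i/\zeta$. This is a primary vector if $r_i=1$, and an irregular vector as in [GT] otherwise.

Relation (1.4) holds for the Fock vector on which $J_a(\zeta)$ has polar part $k\delta_{aN}/\zeta$. To see it, write (1.2) as $(\mathsf D-J_N)\sum_jU'_j\mathsf D^{N-1-j}$ and take $u_j=U'_j(0)u_0$. This is a fully degenerate field, of the kind used in [RT, Ri]. △

Let $\mathcal M$ be the tensor product, over $Z\otimes\Bbbk(q_1,\dots,q_g)$, of the $M_i$ placed at the $t_i$ and of degenerate modules placed at the $q_\ell$. The letter $o$ denotes any of these points.

**Definition 1.2.** The space $\mathscr T$ of *Toda covacua* is the quotient of $\mathcal M$ by the span of the vectors
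$$\sum_o\operatorname{Res}_{z=o}\varphi(z)\,a^{(o)}(z-o)\,m .\tag{1.5}$$
Here $m\in\mathcal M$, the field $a\in\mathcal W$ has conformal weight $h$, and $\varphi=O(z^{h-2})$ is a rational function whose finite poles are marked points.

The growth condition says that infinity is a tame point of unspecified weight. The commuting operators $\nabla^{\mathcal W}_o=\partial_o+L_{-1}^{(o)}$ descend to $\mathscr T$. Put
$$\mathcal D=Z\otimes\Bbbk(q)\langle p_1,\dots,p_g\rangle,\qquad[q_\ell,p_{\ell'}]=\delta_{\ell\ell'},\qquad\mathbb D=\operatorname{Frac}\mathcal D .$$
Then $\mathscr T$ is a right $\mathcal D$-module, with $m\,p_\ell=\nabla^{\mathcal W}_{q_\ell}m$.

## 2. Microlocal algebras

### 2.1. Cyclic vectors

Set $\Delta(A)=\det(v,Av,\dots,A^{N-1}v)$. Note that the currents of $\mathfrak p$ fill the rows $2,\dots,N$ of $A$.

**Lemma 2.1.**

1. *One has $\Delta\in S(\mathfrak p_0)$. The group $P$ acts simply transitively on $\{\Delta\ne0\}\subset\mathfrak p^*$, and $\{\Delta\ne0\}\subset\mathfrak g$ is the product of $P$ with the space of companion matrices.*
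2. *The polynomial $\Delta$ is irreducible. For a generic numerical $A(z)$, the polynomial $f^\nu\Delta(A(z))$ has $g$ simple roots $\bar q_\ell$, distinct from the $t_i$. At each root the vectors $v,Av,\dots,A^{N-2}v$ are independent.*

*Proof.* (1) Changing the first row of $A$, or adding a scalar, does not change $\Delta$. If $\Delta\ne0$, there is a unique basis $\eta_0=v,\dots,\eta_{N-1}$ with $A\eta_{j-1}\equiv\eta_j$ modulo $v$, where $\eta_N=0$. In this basis $A$ is a companion matrix.

(2) The matrices for which $v$ generates a subspace of dimension $j$ form an irreducible set of codimension $N-j$. So $\{\Delta=0\}$ is irreducible, with $j=N-1$ generically. On matrices supported on the subdiagonal $\Delta$ is linear in $A_{N,N-1}$, so it is not a proper power. The rest is generic transversality for the submersion $(A,z)\mapsto f(z)A(z)$, also at $z=\infty$. ∎

### 2.2. The algebras

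Let $\mathbb V=U(s^{-1}\mathfrak g[s^{-1}])$. It has the derivation $\partial=-\partial_s$ and is graded by conformal weight. Put $\mathsf x=-xs^{-1}$ and $\mathsf A_{ab}=\mathsf E_{ba}$. There is a homomorphism of differential algebras $a\mapsto a(z)$ sending $\mathsf x$ to $x(z)$.

We use the following microlocalisations, in the sense of App. A.

- $\widehat{\mathbb V}$ is obtained from $\mathbb V$ by inverting the symbol $\Delta(\mathsf A)$.
- $\widehat K\supset K$ is obtained from $\mathcal U$ by inverting all nonzero symbols and adjoining the $\bar q_\ell$. It is a skew field.
- $\widehat K_z$ is defined likewise, with symbols rational in $z$ and poles allowed at the $t_i$ and $\bar q_\ell$. With several variables we also allow poles on the diagonals.

The map $a\mapsto a(z)$ extends to $\widehat{\mathbb V}\to\widehat K_z$. A subscript $\mathfrak p$ or $\mathfrak p_0$ means that only the currents of that subalgebra are used.

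### 2.3. Two vacuum structures

The space $\mathbb V$ is a vacuum module generated by $1$ in two ways. In the *physical* one, of shifted level $k$, the negative modes act by $x_{-m}a=-a\,(xs^{-m})$. This is the vertex algebra of Thm. 1. In the *auxiliary* one, of shifted level $1-k$, they act by $\check x_{-m}a=(xs^{-m})\,a$.

In both cases the zero modes act by $\operatorname{ad}$, and on symbols the nonnegative modes give the action of $\mathfrak g[[s]]$ on jets. For $n\ge-1$ we have the operators $L_n$ with $L_n1=0$ and $[L_n,x_m]=-mx_{m+n}$, and likewise $\check L_n$. All of them extend to $\widehat{\mathbb V}$.

**Lemma 2.2.** *Let $x$ range over $\mathfrak p$, and $n$ over $\mathbb Z_{\ge0}$.*

1. *If $0\ne a\in\widehat{\mathbb V}_{\mathfrak p}$ satisfies $\check x_na=-m\delta_{n0}\operatorname{tr}(x)\,a$, then its symbol is a constant multiple of $\Delta^m$.*
2. *If $b$ is killed by the auxiliary $\mathfrak p_0[[s]]$, then $\check x_n(ab)=(\check x_na)b+a\,\check x_nb$ for $a\in\widehat{\mathbb V}_{\mathfrak p}$.*

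*Proof.* (1) The group $P[[s]]$ is transitive on the jets of $\{\Delta\neq0\}\subset\mathfrak p^*$. (2) When $\check x_n$ is moved through $a$, every other term ends with a nonnegative mode of a commutator, applied to $b$. ∎

### 2.4. Correlators

Place copies of $\mathbb V$ at points $z_1,\dots,z_m$. Consider the Lie algebra of $\mathfrak g$-valued functions $X$ with poles at these points and vanishing at infinity. In either structure, $\mathbb V^{\otimes m}$ is freely generated over it by $1^{\otimes m}$. So there are unique $\mathcal U$-valued correlators, equal to $1$ on $1^{\otimes m}$, such that
$$\langle X\mathbf a\rangle=-\langle\mathbf a\rangle\operatorname{ev}(X)\quad\text{(physical)},\qquad\langle X\mathbf a\rangle^\vee=\operatorname{ev}(X)\langle\mathbf a\rangle^\vee\quad\text{(auxiliary)}.\tag{2.1}$$
They are symmetric, and both reduce to $a(z)$ for one point. The physical ones are the usual WZNW correlators and obey the operator product expansion. Both extend to $\widehat{\mathbb V}$.

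With the first argument placed at $z$, (2.1) gives
$$\langle a\mathsf x,\mathbf a\rangle=\langle a,\mathbf a\rangle\,x(z)+\sum_i\sum_{n\ge0}(z-z_i)^{-n-1}\langle a,x_n^{(i)}\mathbf a\rangle .\tag{2.2}$$
Suppose that $b\in\widehat{\mathbb V}_{\mathfrak p}$, and that $a'$ and the factors of $\mathbf a$ are killed by the physical $\mathfrak p[[s]]$. Then all contractions vanish, and
$$\langle ab,\mathbf a\rangle=\langle a,\mathbf a\rangle\,b(z),\qquad Y(b,z)a'=a'\,e^{z\partial}b,\tag{2.3}$$
where $Y$ is the vertex operator. The same holds with $\mathfrak p_0$ in place of $\mathfrak p$.

## 3. The scalar operator

Let $\nabla=\alpha\partial+\mathsf A$ act on $V\otimes\widehat{\mathbb V}$, and put $\xi_j=\nabla^jv$. The symbol of the matrix $(\xi_0,\dots,\xi_{N-1})$ has determinant $\Delta$. Hence (0.1) has a unique solution $W_j\in\widehat{\mathbb V}$, of conformal weight $j$. Its symbol is the $j$-th coefficient of the characteristic polynomial of $\mathsf A$.

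Put $W_0=1$ and reorder the operator as $\sum_jW_j\mathsf D^{N-j}=\sum_j\mathsf D^{N-j}\widetilde W_j$. Then (0.1) becomes the *Horner scheme*
$$\eta_0=v,\qquad\eta_j=\nabla\eta_{j-1}+v\,\widetilde W_j,\qquad\eta_N=0 .\tag{3.1}$$
We use uniqueness in the following form:

**(U)** If $\zeta_0=\zeta_N=0$ and $\zeta_j=\nabla\zeta_{j-1}+va_j$, then all $\zeta_j$ and $a_j$ vanish.

In particular the vectors $\eta_j$ do not change when the first row of $\mathsf A$ is modified. So their components $\eta_{j,b}$ lie in $\widehat{\mathbb V}_{\mathfrak p}$.

**Proposition 3.1.** *For $x\in\mathfrak p$ and $n\ge0$ one has $\check x_n\eta_j=-\delta_{n0}\,x\eta_j$ and $\operatorname{ad}(x)W_j=0$.*

*Proof.* The operator $\operatorname{ad}(x)+x$ commutes with $\nabla$ and kills $v$, so (U) gives the case $n=0$. For $n\ge1$,
$$[\check x_n,\nabla]=\alpha n\,\check x_{n-1}-\sum_{a,b}E_{ab}\otimes[x,E_{ba}]^\vee_{n-1}+\delta_{n1}\bigl((\alpha+N)x-\operatorname{tr}x\bigr).$$
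Apply this to $\eta=\eta_{j-1}$, and look at a row $a\ge2$. It only involves modes of $\mathfrak p$. For $n=1$ it equals
$$-\alpha(x\eta)_a+\bigl(\operatorname{tr}(x)\eta_a-N(x\eta)_a\bigr)+(\alpha+N)(x\eta)_a-\operatorname{tr}(x)\eta_a=0,$$
and for $n\ge2$ it vanishes by induction on $n$. Now apply (U) to $\zeta_j=\check x_n\eta_j$. ∎

The first row of the same computation gives, still with $\eta=\eta_{j-1}$,
$$\check x_1\widetilde W_j=\operatorname{tr}(x)\eta_1-N(x\eta)_1+\sum_b\operatorname{ad}[x,E_{b1}]\,\eta_b .\tag{3.2}$$

Define $\beta$ and $\tau$ by
$$W_1=-\operatorname{tr}\mathsf A-k\beta,\qquad k\tau=\tfrac12\operatorname{tr}\mathsf A^2-\tfrac12W_1^2+\widetilde W_2-\tfrac12\partial\bigl(NW_1+\operatorname{tr}\mathsf A\bigr).\tag{3.3}$$

**Proposition 3.2.** *The elements $\beta$ and $\tau$ lie in $\widehat{\mathbb V}_{\mathfrak p}$. For $x\in\mathfrak p$ and $n\ge0$,*
$$\check x_n\beta=-\delta_{n1}\operatorname{tr}x,\qquad\check x_n\tau=\delta_{n1}\mathsf x .$$
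*The symbol of $\beta$ is $\partial\Delta/\Delta$, and $\tau$ has order at most one.*

*Proof.* See § B.1. ∎

## 4. Separated variables

### 4.1. Ward identities

Consider the following derivation of $\mathcal U$, depending on $w$:
$$\mathcal E(w)=\sum_i\Bigl(\frac{\partial_{t_i}}{w-t_i}+\sum_{n\ge0}\frac{(s^{n+1}\partial_s)^{(i)}}{(w-t_i)^{n+2}}\Bigr).$$
If $X$ does not depend on $t$, then $\mathcal E(w)\operatorname{ev}(X)=\operatorname{ev}(X^w)$, where $X^w=\partial_sX/(w-s)$.

Put $\rho=\sum_i\sum_{n\ge-1}L_n^{(i)}(w-z_i)^{-n-2}$, and define $\check\rho$ likewise. Let $\theta a$ be the first-order variation of $a(z)$ under $A(z)\mapsto A(z)+(z-w)^{-2}\cdot1$. Finally put $S=\frac1{2k}\operatorname{tr}\mathsf A^2$.

**Lemma 4.1.** *Place the last argument at $w$. For $a\in\widehat{\mathbb V}_{\mathfrak p}$ and $\mathbf a\in\widehat{\mathbb V}^{\otimes m}$,*
$$\langle a,\beta\rangle^\vee=a(z)\beta(w)+\theta a,\tag{4.1}$$
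$$\langle a,\tau\rangle^\vee=a(z)\tau(w)-\mathcal E(w)a(z)-(\check\rho a)(z),\tag{4.2}$$
$$\langle\mathbf a,S\rangle=S(w)\langle\mathbf a\rangle+\mathcal E(w)\langle\mathbf a\rangle+\langle\rho\,\mathbf a\rangle .\tag{4.3}$$
*Moreover $\theta\beta=0$ and $\theta\tau=-\beta(z)(z-w)^{-2}-2\nu(z-w)^{-3}$.*

*Proof.* See § B.2. ∎

### 4.2. Canonical relations

Let $\Theta(w)=\mathcal E(w)+\tau(w)$. Define
$$q_\ell=\operatorname{Res}_{\bar q_\ell}z\beta(z),\qquad p_\ell=-\operatorname{Res}_{\bar q_\ell}\Theta,\qquad\Theta_i=\operatorname{Res}_{t_i}\Theta=\partial_{t_i}+\tau_i,$$
where $\tau_i=\operatorname{Res}_{t_i}\tau$. These operators commute with $Z$ and with the diagonal $\mathfrak p$.

**Proposition 4.2.** *One has $[q_\ell,p_\ell]=1$, and all other commutators among the $q_\ell$, $p_\ell$ and $\Theta_i$ vanish. This defines an embedding $\mathbb D\subset\widehat K$, and*
$$\beta(z)=\sum_\ell(z-q_\ell)^{-1}-\nu f'/f .\tag{4.4}$$

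*Proof.* Compute each of $\langle\beta,\beta\rangle^\vee$, $\langle\beta,\tau\rangle^\vee$ and $\langle\tau,\tau\rangle^\vee$ in two ways, using Lem. 4.1 and symmetry. This gives
$$[\beta(z),\beta(w)]=0,\qquad[\Theta(w),\beta(z)]=\frac{\beta(w)}{(w-z)^2}+\cdots,\qquad[\Theta(z),\Theta(w)]=[\mathcal E(z),\mathcal E(w)]+\cdots .$$
In the second relation the dots are a sum of terms $a(z)(w-z)^{-m}$. In the third they also include terms $a(w)(w-z)^{-m}$.

Let $\Theta_o$ be the residue of $\Theta$ at $o\in\{t_i,\bar q_\ell\}$, and $\beta_o$ the polar part of $\beta$. Taking residues removes the dots:
$$[\Theta_o,\Theta_{o'}]=0,\qquad[\Theta_o,\beta(z)]=-\partial_z\beta_o(z).$$
So the moments $\mu_{\ell m}=\operatorname{Res}_{\bar q_\ell}z^m\beta(z)$ commute with each other and with $\Theta_o$ for $o\ne\bar q_\ell$, while $[\mu_{\ell m},p_\ell]=m\mu_{\ell,m-1}$. The symbol of $\mu_{\ell m}$ is $\bar q_\ell^{\,m}$.

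Consider the symbols of the $q_\ell$, of the $p_\ell$, and of a basis of the diagonal $\mathfrak p$. Their matrix of Poisson brackets is nondegenerate, by these relations and Lem. 2.1(1). Their number is $2g+2\nu=d\dim\mathfrak p$, which is the dimension of the phase space of $\widehat K_{\mathfrak p}$. A symbol that Poisson-commutes with them is therefore constant. Hence *an element of $\widehat K_{\mathfrak p}$ of negative order which commutes with all $q_\ell$, $p_\ell$ and $\mathfrak p$ is zero.*

Apply this to $\mu_{\ell0}-1$, and then inductively to $\mu_{\ell m}-q_\ell^m$. We get $[q_\ell,p_\ell]=1$ and $\beta_{\bar q_\ell}=(z-q_\ell)^{-1}$. Applying it to the difference of the two sides of (4.4) proves that formula.

Finally, the symbols of the generators of $Z$ are independent Casimirs. Together with the symbols of $q$ and $p$ they are thus algebraically independent, and $\mathcal D$ embeds. ∎

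From now on $\Bbbk(q)$ acts on $\widehat K$ from the right. In Laurent expansions the powers of $z-q_\ell$ are written to the right of the coefficients. Put $Q(z)=\prod_\ell(z-q_\ell)$.

**Proposition 4.3.** *One has $Q\in K[z]$ and $W_j(z)=R_j(z)Q(z)^{-1}f^{-j}$, where $R_j\in K[z]$ has degree at most $g+j(d-1)$.*

*Proof.* The vector $f^j\xi_j(z)$ is polynomial of degree at most $j(d-1)$. Consider the right $K$-linear map
$$\bigoplus_{j=0}^NK[z]_{\le g+j(d-1)}\longrightarrow V\otimes K[z]_{\le g+N(d-1)},\qquad(R_j)\longmapsto\sum_jf^{N-j}\xi_{N-j}R_j .\tag{4.5}$$
The dimension of the source exceeds that of the target by $g+1-\nu(d-1)=1$. A nonzero element of the kernel satisfies $W_jR_0=R_jf^{-j}$, so $R_0\ne0$.

In particular $W_1R_0$ is regular at the $\bar q_\ell$. Since $k\ne0$, (4.4) shows that each $z-q_\ell$ divides $R_0$ on the left. So $Q$ does too, and $R_0=Q$ once it is made monic. ∎

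The proof also shows that (4.5) has a one-dimensional kernel, so it is surjective.

### 4.3. Polynomiality

**Proposition 4.4.** *There is an element $B\in\mathbb V_{\mathfrak p_0}$, of weight $\nu$ and symbol $\Delta$, with $\check x_nB=-\delta_{n0}\operatorname{tr}(x)B$ for $x\in\mathfrak p$ and $n\ge0$. It satisfies $W_jB\in\mathbb V$ and*
$$B(z)=Q(z)\,b_0\,f^{-\nu},\tag{4.6}$$
*where $b_0$ lies in the diagonal $U(\mathfrak p)$.*

*Proof.* We first construct $B$ in $\widehat{\mathbb V}_{\mathfrak p}$, order by order, starting from $\Delta$. At each step the leading term of the error, divided by $\Delta$, is a 1-cocycle of $\mathfrak p[[s]]$ which vanishes on $\mathfrak p$. By Lem. 2.1(1) it takes values in the functions on $P[[s]]$. So it is a closed 1-form on a finite truncation of the affine space $P[[s]]/P$. It is exact, and a homogeneous primitive gives the next correction.

By Lem. 2.2(2) and Prop. 3.2, the element $\partial B-\beta B$ satisfies the same equations as $B$. It has weight $\nu+1$, so it vanishes by Lem. 2.2(1). Now (4.4) gives (4.6) with some $b_0\in\widehat K$. By Prop. 4.3, $B(z)$ and $W_j(z)B(z)$ are regular at the $\bar q_\ell$, for every choice of depths.

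An element $a\in\widehat{\mathbb V}$ with this property lies in $\mathbb V$. Otherwise, after subtracting an element of $\mathbb V$, its symbol has a pole along the irreducible divisor $\Delta=0$. For large $d$ the relevant jet of $A(z)$ is arbitrary, so this pole survives in $a(z)$, which is a contradiction.

Thus $B$ and $W_jB$ are polynomial. Letting $z\to\infty$ shows that $b_0\in U(\mathfrak p)$.

Finally, the derivations $\partial^{m'}\mathsf x\mapsto\delta_{mm'}\operatorname{tr}x$ commute with the $\check x_n$ for $n\ge0$, and they lower the weight. By Lem. 2.2(1) they kill $B$, which means that $B\in\mathbb V_{\mathfrak p_0}$. ∎

As $b_0$ commutes with the $q_\ell$, the operators $B(z)$ commute.

## 5. Null-vector equations

Let $M$ be a right $\mathcal D$-module and $F\in M$. We say that $M$-valued rational functions $G_1(z),\dots,G_N(z)$ satisfy the *null-vector equations* for $F$ if
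$$\begin{aligned}
G_j&=O(z^{-j})&&\text{at }\infty,\\
G_j&=F\gamma_{ij}+O\bigl((z-t_i)^{-(j-1)r_i}\bigr)&&\text{at }t_i,\\
G_j&=-kF_{\ell,j-1}(z-q_\ell)^{-1}+F_{\ell j}-F_{\ell,j-1}\,p_\ell+O(z-q_\ell)&&\text{at }q_\ell,
\end{aligned}\tag{5.1}$$
for some $F_{\ell j}\in M$ with $F_{\ell0}=F$ and $F_{\ell N}=0$. By (1.3)–(1.5), these equations hold when $F$ is a Toda block and $G_j$ is the same block with $U_j(z)$ inserted. For $N=2$ they are the BPZ equations.

**Proposition 5.1.** *The functions $W_j(z)$ satisfy (5.1) in $\widehat K$, for $F=1$.*

*Proof.* The condition at infinity follows from Prop. 4.3.

At $t_i$ use the notation of § 1.2, and let $\vartheta=\zeta^r\nabla$. By Lem. 2.1(2), the vectors $v,\vartheta v,\dots,\vartheta^{N-1}v$ form a basis of the vectors regular at $t_i$. Modulo $\zeta^r$ the operator $\vartheta$ is multiplication by $\zeta^rA(z)$. So the relation that expresses $\vartheta^Nv$ in this basis has coefficients congruent to the $c_{ij}$. This is the second condition.

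At $q=q_\ell$ write $p=p_\ell$, and expand
$$W_j=\varrho_j(z-q)^{-1}+\sigma_j+O(z-q).$$
By (4.4), $\varrho_1=-k$. The residue of the second equation of (3.3) is
$$-kp=\varrho_2+k\sigma_1 .\tag{5.2}$$
Let $\equiv$ denote congruence modulo regular vectors multiplied on the right by $z-q$. By (0.1), the vector $\xi=\sum_{j\ge1}\xi_{N-j}\varrho_j$ equals $\omega\,(z-q)$, where $\omega$ is regular and
$$\omega\equiv-\xi_N-\sum_{j\ge1}\xi_{N-j}\sigma_j .$$
Now $\nabla\xi\equiv\alpha\omega$. Also $\xi p\equiv-\omega$, because $[q,p]=1$. Hence $\nabla\xi-\xi p\equiv(\alpha+1)\omega=k\omega$. In this congruence the terms in $\xi_N$ cancel, and we are left with
$$\sum_{j=1}^N\xi_{N-j}\,\epsilon_j\equiv0,\qquad \epsilon_j=\varrho_{j+1}-\varrho_jp+k\sigma_j,\qquad\varrho_{N+1}=0 .$$
By (5.2), $\epsilon_1=0$. The symbols of $\xi_0,\dots,\xi_{N-2}$ are independent at $\bar q_\ell$, so all the $\epsilon_j$ vanish. This is the third condition, with $F_{\ell,j-1}=-\varrho_j/k$. ∎

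**Proposition 5.2.** *Let $M$ be a right $\mathbb D$-module and $F\in M$. Then (5.1) has exactly one solution with no poles besides the $t_i$ and $q_\ell$.*

*Proof.* Write $G_j=R_jQ^{-1}f^{-j}$, with $\deg R_j\le g+j(d-1)$. There are $(N+1)g+Nd$ unknown coefficients. There are $Nd$ equations at the $t_i$, and $N+1$ at each $q_\ell$ after eliminating the $F_{\ell j}$. So the system is square, and it is enough to show that it has no nonzero solution in $\mathbb D$ when $F=0$.

Filter $\mathbb D$ by the order in $p$. For a nonzero solution let $m=\max_j(\operatorname{ord}G_j-j)$, and let $\bar G_j$ be the symbol of $G_j$ in degree $m+j$. The constant terms in (5.1) show inductively that $\operatorname{ord}F_{\ell j}\le m+j$. So $\bar G_j$ is regular at the $q_\ell$, and
$$\sum_j\bar G_j(q_\ell)\,p_\ell^{N-j}=0,\qquad1\le\ell\le g.\tag{5.3}$$
Moreover $f^{j-1}\bar G_j$ is a polynomial of degree less than $(j-1)(d-1)$. Thus $\sum_j\bar G_j(z)p^{N-j}$ lies in a fixed $g$-dimensional space of functions on the plane, and it vanishes at $g$ generic points. It is therefore zero, a contradiction. ∎

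**Proposition 5.3.** *One has $K^{\mathfrak p}=\mathbb D^{S_g}$.*

*Proof.* Put $K'=\mathbb D^{S_g}$. This skew field is generated by $Z$, the symmetric functions of the $q_\ell$, and the sums $\sum_\ell p_\ell q_\ell^m$. These lie in $K$ by Prop. 4.3 and (5.2). Hence $K'\subseteq K^{\mathfrak p}$. By Props. 5.1–5.2 and symmetry, the polynomials $R_j$ have coefficients in $K'$.

Inside $V\otimes K((z^{-1}))$ consider $E'=\bigoplus_{j<N}\xi_jK'((z^{-1}))$. It is stable under $\nabla$, and $E'\otimes_{K'}K$ injects. Call a $K$-subspace *rational* if it is spanned by its intersection with $E'$.

Let $E$ be the target of (4.5). It is rational, since (4.5) is surjective. Hence so is $V\otimes K=E\cap z^{-g-N(d-1)}E$. The $K'$-form $V'=(V\otimes K)\cap E'$ contains $v$. It is preserved by all coefficients of $A(z)$, because $f\nabla V'\subseteq V'[z]$.

Run the Horner scheme for the constant matrix $\lim_{z\to\infty}zA(z)$. It gives a basis of $V'$ whose entries lie in $K_P=\operatorname{Frac}(\Bbbk\otimes U(\mathfrak p))$, for the diagonal $\mathfrak p$. In this basis $A(z)$ has coefficients in $K'$. So $K$ is generated by the commuting skew fields $K'$ and $K_P$.

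By Lem. 2.1(1) the centre of $K_P$ is $\Bbbk$. Hence $R=K'\otimes_\Bbbk K_P$ is simple, and $K=\operatorname{Frac}R$. For $a\in K^{\mathfrak p}$, the set $\{b\in R:ab\in R\}$ is a nonzero $K_P$-bimodule, so it contains a nonzero $b\in K'$. Then $ab\in R^{\mathfrak p}=K'$, and $a\in K'$. ∎

By (3.3) and Prop. 4.3 we have $\tau_i\in K^{\mathfrak p}$. This completes the proof of Thm. 2.

## 6. The $\mathcal W$-algebra as a commutant

From here on we use the physical vacuum structure.

**Proposition 6.1.** *For $x\in\mathfrak p$ and $n\ge0$ one has $x_nW_j=0$ and $x_nB=-\delta_{n0}\operatorname{tr}(x)B$.*

*Proof.* See § B.3. ∎

Let $\mathcal C_0\subset\mathbb V$ be the vertex subalgebra of $\mathfrak p_0[[s]]$-invariants. By (2.3), it contains $W_jB$, the element $B$ is central in it, and the localisation $\mathcal C_0[B^{-1}]$ equals $\bigcup_m\mathcal C_0B^{-m}\subset\widehat{\mathbb V}$. Let $\mathcal C$ be the subalgebra of $\mathfrak p[[s]]$-invariants of this localisation. It is the space considered in Thm. 1, and it contains the $W_j$.

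The strictly upper triangular matrices lie in $\mathfrak p_0$, so the elements of $\mathcal C_0$ are Drinfeld–Sokolov cocycles. Taking cohomology classes and applying the Miura map [FB, Ch. 15] gives a homomorphism $\mu$ from $\mathcal C_0$ to the vertex algebra of the bosons $J_a$.

**Lemma 6.2.** *One has $\mu(B)=1$ and $\mu(W_jB)=U_j$.*

*Proof.* See § B.4. ∎

*Proof of Theorem 1.* By the lemma, $\mu$ extends to $\mathcal C_0[B^{-1}]$ and sends $W_j$ to $U_j$.

The symbol of an element of $\mathcal C$ is a $P[[s]]$-invariant function on the jets of $\{\Delta\ne0\}\subset\mathfrak g$. By Lem. 2.1(1) it is a differential polynomial in the symbols of the $W_j$. In particular its degree is nonnegative. By induction on the order, $\mathcal C$ is spanned by ordered monomials in the derivatives of the $W_j$. Their images form a basis of $\mathcal W$. So $\mu\colon\mathcal C\to\mathcal W$ is an isomorphism. ∎

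## 7. The correspondence

Identify $\mathcal W$ with $\mathcal C$. For elements $a_iB^{-m_i}\in\mathcal W$, with $a_i\in\mathcal C_0$, formula (2.3) for $\mathfrak p_0$ gives
$$\langle a_1B^{-m_1},a_2B^{-m_2},\dots\rangle=\langle a_1,a_2,\dots\rangle\prod_iB(z_i)^{-m_i}.\tag{7.1}$$
These correlators commute with the diagonal $\mathfrak p$. By (4.6) and Prop. 5.3, they are $\mathbb D$-valued rational functions, with poles on the diagonals and at the marked points. In each variable the pole order at a marked point is bounded independently of the other insertions. An insertion of weight $h$ is $O(z^{-h})$ at infinity.

**Lemma 7.1.** *For $\mathbf a\in\mathcal W^{\otimes m}$, the functions $G_j=\langle W_j,\mathbf a\rangle$ satisfy (5.1) for $F=\langle\mathbf a\rangle$.*

*Proof.* The first row of (3.1) reads
$$\widetilde W_j=\eta_{j,1}-\alpha\,\partial\eta_{j-1,1}-\sum_b\mathsf A_{1b}\,\eta_{j-1,b}.$$
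The $\eta_{j,b}$ lie in $\widehat{\mathbb V}_{\mathfrak p}$. So by (2.2)–(2.3), only the $\mathsf A_{1b}$ contract with $\mathbf a$. It follows that
$$G_j=\langle\mathbf a\rangle W_j(z)+\sum_{\varphi,b}c_{\varphi,b}\bigl(W_j^{\varphi,b}(z)-W_j(z)\bigr).$$
Here $\varphi$ runs over the functions $(z-z_i)^{-n-1}$, the coefficients $c_{\varphi,b}$ do not depend on $z$, and $W_j^{\varphi,b}$ solves (0.1) for the matrix $A(z)+\varphi(z)E_{1b}$. It is enough to show that the $W_j^{\varphi,b}$ satisfy (5.1) for $F=1$.

Their scalar operator differs from the original one by $-\mathcal N_b\circ\varphi$, where $\mathcal N_b=\sum_j\mathsf D^{N-j}\eta_{j-1,b}$. The coefficients of $-\mathcal N_b$, written on the left, are the variations of the $W_j$ under $\mathsf A\mapsto\mathsf A+E_{1b}$. This is an automorphism of $\mathbb V$ fixing $B$, so these coefficients lie in $\mathbb VB^{-1}$. Hence $W_j^{\varphi,b}$ has simple poles at the $q_\ell$, and it is $O(z^{-j})$ at infinity.

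In the notation of Prop. 5.1, $\varrho_1$ is unchanged, $\sigma_1$ changes by $-\delta_{b1}\varphi(q)$, and $\varrho_2$ changes by $k\delta_{b1}\varphi(q)$. So (5.2) still holds. Since $\varphi$ is regular at the marked points, the rest of that proof applies unchanged. ∎

### 7.1. Construction of $\Phi$

Let $\mathbf 1$ be the product of the cyclic vectors, and let the mode $a^i_{(n_i)}$ act at the point $o_i$. Set
$$\Phi\bigl(a^1_{(n_1)}\cdots a^m_{(n_m)}\mathbf 1\bigr)=\operatorname{Res}_{z_1=o_1}\cdots\operatorname{Res}_{z_m=o_m}\langle a^1,\dots,a^m\rangle\prod_i(z_i-o_i)^{n_i},$$
and extend linearly over $Z\otimes\Bbbk(q)$.

At first this is defined on free words in the modes. At each point, divide by the relations that hold in the presence of all further insertions. The operator product expansion and contour deformation make the quotient a smooth $\mathcal W$-module, as in [FB, § 10.3]. The residue theorem shows that $\Phi$ kills (1.5). Lemma 7.1 gives (1.3).

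It also gives (1.4), once we know that $L_{-1}$ acts at $q_\ell$ as right multiplication by $p_\ell$. By the lemma, $U_{1(n)}u_0=-k\delta_{n0}u_0$ for $n\ge0$. Therefore $kL_{-1}u_0=-kU_{1(-1)}u_0-U_{2(0)}u_0$, and (5.1) yields
$$\operatorname{Res}_{w=q_\ell}\langle\mathbf a,T\rangle=\langle\mathbf a\rangle\,p_\ell .$$
We also have $[L_{-1},a_{(n)}]=-na_{(n-1)}$ and $[(z-q_\ell)^n,p_\ell]=-n(z-q_\ell)^{n-1}$. So $\Phi(L_{-1}^{(q_\ell)}m)=\Phi(m)p_\ell$ for every word $m$. Thus $\Phi\colon\mathscr T\to\mathbb D$ is well defined and $\mathcal D$-linear.

By (2.3), the normally ordered square of $W_1=-\operatorname{tr}\mathsf A-k\beta$ is $W_1^2$. Hence (3.3) says that $S-T-\tau$ is a derivative. Take the residue of (4.3) at $w=t_i$, and use $\langle\mathbf a,\tau\rangle=\langle\mathbf a\rangle\tau(w)$. This gives
$$\operatorname{Res}_{w=t_i}\langle\mathbf a,T\rangle=\partial_{t_i}\langle\mathbf a\rangle+\tfrac1kH_i\langle\mathbf a\rangle-\langle\mathbf a\rangle\tau_i=\nabla_i^{\rm KZ}\circ\langle\mathbf a\rangle-\langle\mathbf a\rangle\circ\Theta_i .$$
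On functions of $z$, $t$ and $q$, the commutator with $\Theta_i$ is the derivative $\partial_{t_i}$ at fixed $q$. Taking residues as before gives the formula of Thm. 3.

### 7.2. Injectivity

Filter $\mathcal M$ by giving degree $j$ to the modes of $U_j$ and to the coefficients of $c_{ij}$, and degree one to the operators $L_{-1}^{(q_\ell)}$. Commutators lower this degree, so $\operatorname{gr}\mathcal M$ is a quotient of a polynomial ring.

In $\operatorname{gr}\mathscr T$, the relations (1.5) make the symbols of the $U_j^{(o)}$ into the expansions of one rational function, which is $O(z^{-j})$ at infinity. By (1.4) the vector $u_j$ has degree at most $j$, so this function is regular at the $q_\ell$. By (1.3) it equals $C_j(z)f^{-j}$ with $\deg C_j\le j(d-1)$, and it determines the symbols of $Z$. Eliminating the $u_j$, we see that $\operatorname{gr}\mathscr T$ is a quotient of
$$\mathcal R=\Bbbk(q)[C,p]\Big/\Bigl(p_\ell^N+\sum_jC_j(q_\ell)f(q_\ell)^{-j}p_\ell^{N-j}\Bigr)_{1\le\ell\le g},$$
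where $C$ stands for the coefficients of the $C_j$.

The ring $\mathcal R$ is free over $\Bbbk(q)[C]$. Over $\Bbbk(C)$ it becomes a localisation of the ring of functions on the $g$-th power of the generic spectral curve. That curve is geometrically integral, by Eisenstein's criterion applied to the specialisation $C_1=\dots=C_{N-1}=0$. So $\mathcal R$ is a domain.

The map $\Phi$ is filtered, and the leading term of a correlator is the product of the symbols of the insertions. Hence the composite
$$\mathcal R\twoheadrightarrow\operatorname{gr}\mathscr T\longrightarrow\operatorname{gr}\widehat K$$
is a ring homomorphism. By Prop. 4.2 it is injective on $\operatorname{gr}Z\otimes\Bbbk(q)[p]$. This subring has the same fraction field as $\mathcal R$, because the linear system (5.3) is nondegenerate. So the composite is injective, and therefore $\Phi$ is injective.

Since $\mathbb D$ is flat over $\mathcal D$ and $\Phi(\mathbf 1)=1$, we get $\mathscr T\otimes_{\mathcal D}\mathbb D\simeq\mathbb D$. This proves Thm. 3. ∎

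## 8. Singular modules

Let $\mathcal B\subset\mathcal U$ be the commutative $\Bbbk$-algebra generated by the coefficients of $f^\nu B(z)$, and put $\mathcal K=\mathcal U\otimes_{\mathcal B}\Bbbk(b_0,q)$. This embeds in $\widehat K$, because $\mathbb D\otimes K_P$ does.

By (7.1), $\mathcal K$ contains the image of $\Phi$, and hence the $p_\ell$ and $\tau_i$. It is therefore stable under $\xi\mapsto\xi p_\ell$ and $\xi\mapsto\partial_{t_i}\xi-\xi\tau_i$. If $M$ is a right module for the truncated currents, these operators give a flat connection in $(q,t)$ on $\widetilde M=(\Bbbk\otimes M)\otimes_{\mathcal U}\mathcal K$. We allow meromorphic germs in $t$ as coefficients.

**Corollary 8.1.** *If $\psi(t)\in M$ solves $k\,\partial_{t_i}\psi=\psi H_i$, then $m\mapsto\psi\otimes\Phi(m)$ is a horizontal map $\mathscr T\to\widetilde M$.*

*Suppose that $M$ is the restricted dual of a tensor product of finite singular modules, with very general characters, for a Borel subalgebra in general position with respect to $v$. Then this $\widetilde M$-valued Toda block determines $\psi$.*

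*Proof.* The first claim follows from Thm. 3. For the second we show that $M$ has no $\mathcal B$-torsion.

By [FR, Prop. 4.1] and a comparison of weight spaces, $M$ is itself a product of right singular modules. We may treat the characters as variables of degree one. Then $\operatorname{gr}M$ is the ring of functions on triangular matrices $A(z)=\lambda(z)+n(z)$, with $\lambda$ diagonal. So it suffices that $A\mapsto(\lambda,\Delta(A))$ be dominant.

Choose the basis so that $v=(1,\dots,1)^T$. At $n=0$ the differential of $\log\Delta$ along $n$ is $\sum_{a<b}n_{ab}/(\lambda_a-\lambda_b)$. For generic $\lambda$ this gives every rational function that is bounded at infinity and has at most simple poles at the $g$ zeros of $\Delta$. So the differential is surjective. ∎

## Outlook

Theorem 1 is local, so it should also lead to a correspondence on curves of higher genus. Two further questions are left open. One is to match the connections along the irregular times, as [Su] does for $N=2$. The other is to realise the kernel $\mathcal K$ by convergent integrals, which would give a higher-rank version of the formula of [RT] for correlation functions.

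## Appendix A. Standard notions

**Microlocalisation.** Identify the enveloping algebra of a Lie algebra $\mathfrak a$ with $S(\mathfrak a)$ by symmetrisation. Let $R$ be a graded algebra obtained from $S(\mathfrak a)$ by adjoining scalar variables, localising, and taking étale extensions. Then $\widehat R$ is the space of series $\sum_{m\le m_0}a_m$ with $a_m\in R_m$. The top nonzero term is the *symbol*, and its degree is the *order*.

Call a multilinear map *differential* if it is a sum $\sum_{r\ge r_0}D_r$, where $D_r$ lowers the degree by $r$ and is a differential operator of finite order in each argument, along given homomorphisms of the symbol algebras. Differential operators extend uniquely to localisations and étale extensions. So differential maps extend to the spaces $\widehat R$, and identities between them remain true.

The product is differential. So are the homomorphisms, derivations, modes, vertex operators and correlators used above. Indeed, by the Campbell–Hausdorff formula each of them sends exponentials $e^{X_1},\dots,e^{X_m}$ to $e^{X+X'}$, or to a first-order variation of such an expression. Here $X$ is linear in the $X_i$, and $X'$ is a series of order at least two with values in $\mathfrak a\oplus\mathbb C$. Expanding $e^{X'}$ gives the $D_r$.

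In particular $\widehat R$ is an algebra. By completeness, an element or a matrix with invertible symbol is invertible.

**Residues.** In $\widehat K_z$, regularity and residues are defined term by term. Residues commute with derivations in the other variables, and hence with left and right multiplication by $\widehat K$. Suppose $q\in\widehat K$ has symbol $\bar q$, and $a$ is regular at $\bar q$. Successive approximation gives a unique decomposition $a=a_0+a_1(z-q)$, with $a_0\in\widehat K$ and $a_1$ regular. The same holds with $z-q$ on the left.

## Appendix B. Computations

### B.1. Proof of Prop. 3.2

The case $n=0$ follows from Prop. 3.1, so let $n\ge1$. Let $\pi=1-E_{11}\in\mathfrak p$, with current $\mathsf m$. Put
$$h=\eta_{1,1}=\mathsf A_{11}+W_1=-\mathsf m-k\beta .$$
This shows that $\beta\in\widehat{\mathbb V}_{\mathfrak p}$. We have $\kappa_{1-k}(x,\pi)=-k\operatorname{tr}x$, so $\check x_n\mathsf m=k\delta_{n1}\operatorname{tr}x$. Together with $\check x_nh=0$ this gives the formula for $\beta$.

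By (3.1), $\widetilde W_2=\eta_{2,1}-\alpha\partial h-\mathsf A_{11}h-\sum_{b\ge2}\mathsf A_{1b}\mathsf A_{b1}$. The trace of $\mathsf A$ is central, and $\sum_{b\ge2}[\mathsf A_{b1},\mathsf A_{1b}]=\partial\bigl(N\mathsf m-(N-1)\operatorname{tr}\mathsf A\bigr)$. Writing $\mathsf M$ for the lower right block of $\mathsf A$, we get
$$k\tau=\tfrac12\operatorname{tr}\mathsf M^2-\tfrac12\mathsf m^2-k\,\mathsf m\beta-\tfrac12k^2\beta^2+\eta_{2,1}-\bigl(\alpha+\tfrac N2\bigr)\partial h\ \in\widehat{\mathbb V}_{\mathfrak p}.$$

Let $x$ lie in the lower right block $\mathfrak{gl}_{N-1}$. The last two terms are killed by all $\check x_n$, and the first four by those with $n\ge2$. By the Sugawara computation and Lem. 2.2(2), $\check x_1$ sends the first four terms to
$$k\mathsf x,\qquad-k\operatorname{tr}(x)\,\mathsf m,\qquad k\operatorname{tr}(x)(\mathsf m-k\beta),\qquad k^2\operatorname{tr}(x)\,\beta .$$
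The sum is $k\mathsf x$. For $x=E_{1c}$ use $\check x_n=[\operatorname{ad}x,\check\pi_n]$.

If $\beta$ had order greater than zero, or $\tau$ order greater than one, its symbol would be a nonconstant $P[[s]]$-invariant, which is impossible. The degree-zero part of $\beta$ differs from $\partial\Delta/\Delta$ by an invariant of weight one, which vanishes. ∎

### B.2. Proof of Lem. 4.1

Both sides of each identity are differential in $a$ or $\mathbf a$, and they agree on the vacuum. So it suffices to check that they obey the same recursion.

For (4.1), the recursion (2.1) reads
$$\langle\mathsf xa,\beta\rangle^\vee=x(z)\langle a,\beta\rangle^\vee+\operatorname{tr}(x)(z-w)^{-2}a(z).$$
The right-hand side of (4.1) satisfies it by the Leibniz rule.

For (4.2), let $X=x\otimes\varphi$ have its pole at $z$. Then
$$\langle Xa,\tau\rangle^\vee-\operatorname{ev}(X)\langle a,\tau\rangle^\vee=-\varphi'(w)\langle a,\mathsf x\rangle^\vee .$$
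Since $[\check\rho,X]=-X^w$, the same difference for the right-hand side is $(X^wa)(z)-\operatorname{ev}(X^w)a(z)$. The two agree, by (2.1) applied to $X^w$ and $a\otimes1$. The proof of (4.3) is the same with the factors reversed, using $x_nS=\delta_{n1}\mathsf x$.

Adding a scalar $\varphi(z)$ to $A$ replaces $\mathsf D$ by $\mathsf D-\varphi$ in the scalar operator. To first order, $W_1$ changes by $-N\varphi$, and $\widetilde W_2$ by $\nu\alpha\varphi'-(N-1)\varphi W_1$. By (3.3), $\beta$ is unchanged, and $\tau$ changes by $-\varphi\beta+\nu\varphi'$. ∎

### B.3. Proof of Prop. 6.1

For $y\in\mathfrak g$, let $\phi_y$ be the derivation of $\mathbb V$ given by the shift $\mathsf A\mapsto\mathsf A+y$. It satisfies $[\operatorname{ad}u,\phi_y]=\phi_{[u,y]}$.

When $x_1$ meets a factor $\mathsf y$ of a monomial, it deletes it and acts by $\operatorname{ad}[x,y]+\kappa_k(x,y)$ on the factors to its left. The operator $\check x_1$ instead acts by $-\operatorname{ad}[x,y]-\kappa_{1-k}(x,y)$ on the factors to its right. On differentiated factors the two operators agree. Hence
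$$x_1-\check x_1=\sum_{a,b}\operatorname{ad}[x,E_{ba}]\,\phi_{E_{ab}}+\phi_{(1-2N)x+2\operatorname{tr}x},\tag{B.1}$$
and in the same way
$$L_1-\check L_1=\sum_{a,b}\operatorname{ad}(E_{ba})\,\phi_{E_{ab}}.\tag{B.2}$$

Write $\eta=\eta_{j-1}$. If $y$ is supported in the first row, then (3.1) gives $\phi_y\widetilde W_j=-(y\eta)_1$.

*The mode $x_1$.* Apply (B.1) to $\widetilde W_j$, with $x\in\mathfrak p$. The terms with $a=1$ give $-\sum_b\operatorname{ad}[x,E_{b1}]\eta_b$. In those with $a\ge2$ we move $\operatorname{ad}$ to the right, where it kills $\widetilde W_j$. Now
$$\sum_{a\ge2,\,b}\bigl[[x,E_{ba}],E_{ab}\bigr]+(1-2N)x+2\operatorname{tr}x=\operatorname{tr}(x)E_{11}-NE_{11}x .$$
This matrix is supported in the first row, so the remaining terms give $-\operatorname{tr}(x)\eta_1+N(x\eta)_1$. The total cancels (3.2), and $x_1\widetilde W_j=0$.

*The operator $L_1$.* We have $[\check L_1,\nabla]=2\alpha\check L_0-\sum_{a,b}E_{ab}\otimes\operatorname{ad}E_{ba}$. Define numbers $n_j$ by $n_N=0$ and $n_j-n_{j-1}=2\alpha(j-1)+N$. By Prop. 3.1 we can apply (U) to $\zeta_j=\check L_1\eta_j-n_j\eta_{j-1}$, where $\eta_{-1}=0$. This gives
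$$\check L_1\widetilde W_j=n_{j-1}\widetilde W_{j-1}+N\eta_1+\sum_b\operatorname{ad}(E_{b1})\eta_b .$$
Since $\sum_{a\ge2,\,b}[E_{ba},E_{ab}]=NE_{11}-1$, formula (B.2) gives
$$(L_1-\check L_1)\widetilde W_j=-\sum_b\operatorname{ad}(E_{b1})\eta_b-N\eta_1+(N-j+1)\widetilde W_{j-1}.$$
So the span of the $\widetilde W_j$ is stable under $L_1$. As $[L_1,x_n]=-nx_{n+1}$, it is killed by all $x_n$ with $n\ge0$. The $W_j$ are combinations of derivatives of the $\widetilde W_j$, so they are killed too.

*The element $B$.* Since $B\in\mathbb V_{\mathfrak p_0}$, we have $\phi_yB=0$ when $y$ is scalar or supported in the first row. Also $\check L_1B=0$, by Lem. 2.2(1). The same manipulations of (B.1) and (B.2) give $x_1B=L_1B=0$. ∎

### B.4. Proof of Lem. 6.2

Let $\mathcal I\subset\mathbb V$ be the left ideal generated by the elements $\partial^m(\mathsf A_{ab}-\delta_{a,b+1})$ with $a>b$ and $m\ge0$. By PBW, $\mathbb V/\mathcal I$ is identified with the algebra generated by the $\mathsf A_{ab}$ with $a\le b$ and their derivatives.

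Project the Drinfeld–Sokolov complex onto the ghost vacuum, and reduce modulo $\mathcal I$. This kills coboundaries, and it sends monomials in the ghost-corrected Borel currents to the same monomials in the bare currents. Every class has a representative made of such monomials [FB, § 15.2]. So $\mu(a)$ is obtained by reducing $a$ modulo $\mathcal I$, deleting the off-diagonal currents, and replacing $\mathsf A_{aa}$ by $J_a$.

Give $\partial^m\mathsf A_{ab}$ the weight $m+1+b-a$. Then $\mathcal I$ is homogeneous, $B$ has weight zero, and the weight-zero part of $\mathbb V/\mathcal I$ is $\mathbb C$. So $B$ reduces to the value of $\Delta$ on the matrix $\sum_aE_{a+1,a}$, which is $1$.

The classes of the $W_jB$ therefore solve (0.1) in $V\otimes\mathbb V/\mathcal I$. The solution is unique. Indeed, for the filtration $\deg\partial^m\mathsf A_{ab}=1+b-a$, the matrix $(\xi_0,\dots,\xi_{N-1})$ acts on the graded module by a unitriangular matrix.

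We now exhibit this solution. In $\mathbb V^{\rm op}[\mathsf D]$ define
$$\mathcal L_N=1,\qquad\mathcal L_{a-1}=\mathcal L_a\mathsf D-\sum_{b\ge a}\mathcal L_b\,\mathsf A_{ab}.$$
Write $\mathcal L_b=\sum_m\mathsf D^{N-1-m}\eta'_{m,b}$ for $b\ge1$, and $\mathcal L_0=\sum_j\mathsf D^{N-j}\widetilde W'_j$.

The element $\eta'_{m,b}$ only involves the $\mathsf A_{ce}$ with $b<c\le e$. For $a>b$, commuting $\mathsf A_{ab}$ past these currents only produces positive-order derivatives of the $\mathsf A_{cb}$ with $c>b$, which lie in $\mathcal I$. So
$$\mathsf A_{ab}\,\eta'_{m,b}\equiv\delta_{a,b+1}\,\eta'_{m,b}\pmod{\mathcal I},\qquad a>b.$$
Comparing coefficients in the recursion now shows that $(\eta',\widetilde W')$ solves (3.1) modulo $\mathcal I$. After deleting the off-diagonal currents, $\mathcal L_0$ becomes $(\mathsf D-J_N)\cdots(\mathsf D-J_1)$. ∎
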